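\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}

\title{Banach rigidity and Kazhdan groups acting on dendrites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a criterion, based on bounded generation and commuting conjugates, which forces a finitely generated group to fix a point whenever it acts isometrically on a uniformly convex Banach space. We apply it to Wa\.zewski's universal dendrite: every countable group of homeomorphisms of this dendrite lies in a finitely generated simple group of homeomorphisms which acts minimally and has Kazhdan's Property (T). This gives the first countable Kazhdan groups acting non-elementarily on a dendrite, and settles a problem going back to Duchesne and Monod.
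\end{abstract}

\tableofcontents

\section{Introduction}

Fixed-point properties for different classes of spaces are often related, and a basic example concerns trees. A countable group has \emph{Kazhdan's Property (T)} if and only if each of its affine isometric actions on a real Hilbert space fixes a point. Alperin \cite{Alperin} and Watatani \cite{Watatani} proved that such a group satisfies Serre's Property (FA), and the same argument gives a fixed point for isometric actions on real trees. We refer to \cite{BHV} for these results. The argument turns the invariant metric of the tree into an action on a Hilbert space, so it says nothing about actions by homeomorphisms.

The topological counterpart of a tree is a \emph{dendrite}, ie., a compact, connected, locally connected metrisable space containing no simple closed curve. An action on a dendrite is \emph{elementary} if it preserves a point or a pair of points. Duchesne and Monod \cite{DM} showed that much of the theory of groups acting on trees survives in this setting. For instance, a group acting non-elementarily contains a non-abelian free subgroup, and every action of a lattice in a simple algebraic group of rank at least two is elementary. These lattices are the standard examples of Kazhdan groups, which leads to the following problem.

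\begin{center}
\emph{Can a countable Kazhdan group act non-elementarily on a dendrite?}
\end{center}

The problem goes back to \cite{DM,DMstructure}, and it is recorded as open in the introduction of \cite{Duchesne}. To our knowledge, the only positive results so far concern uncountable topological groups. Homeomorphism groups of Wa\.zewski dendrites, and some of their closed subgroups, have Property (T) as Polish groups \cite{DMstructure,Duchesne}. This is a statement about their continuous representations, and it does not produce any countable Kazhdan subgroup.

In this article, we answer the question positively. Our starting point is the strategy by which Genevois \cite{Genevois} proved that Thompson's group $V$ has no action of general type on a hyperbolic space; see also its dynamical version in \cite{NL}. He writes every element of $V$ as a product of four \emph{reducible} elements, each of which is the identity on an interval of definite size. Since reducible elements commute with many of their conjugates, he is able to bound their displacements uniformly, and a bounded orbit follows. The uniform bound in \cite{Genevois} comes from hyperbolic geometry. It has no analogue for actions of $V$ on Hilbert spaces, because $V$ is a-T-menable. Our first result says that the strategy does work in Hilbert spaces, and in many Banach spaces, if the group contains a suitable image of itself. We write $[g,h]=ghg^{-1}h^{-1}$.

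\begin{thm}\label{main:criterion}
Let $G$ be a finitely generated group. Assume that an endomorphism $\varphi : G \to G$, a subset $R \subset G$ and elements $a,b,c \in G$ satisfy the following conditions.
\begin{itemize}
	\item There are a finite set $F \subset G$ and an integer $N$ such that each element of $G$ is a product of at most $N$ elements of $R \cup F$.
	\item For all $g,h \in G$,
	$$[\varphi(g),a\varphi(h)a^{-1}]=1 \quad \text{and} \quad b\varphi(g)b^{-1}=\varphi(g) \cdot a\varphi(g)a^{-1}.$$
	\item For all $r \in R$, one has $r=[c,\varphi(r)]$.
\end{itemize}
Then every affine isometric action of $G$ on a uniformly convex Banach space has a fixed point. In particular, $G$ has Property (T).
\end{thm}

We apply this criterion to \emph{Wa\.zewski's universal dendrite} $D$, the dendrite whose branch points have infinite order and are dense in every arc.

\begin{thm}\label{main:dendrite}
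Every countable subgroup of $\Homeo(D)$ lies in a finitely generated subgroup $G \leq \Homeo(D)$ such that:
\begin{itemize}
	\item $G$ is simple;
	\item all the $G$-orbits in $D$ are dense, so the action is non-elementary;
	\item every affine isometric action of $G$ on a uniformly convex Banach space has a fixed point, so $G$ has Property (T).
\end{itemize}
\end{thm}

Thus the theorem of Alperin and Watatani has no topological version, even when Property (T) is strengthened to the fixed-point property for all uniformly convex spaces. In particular, the rigidity of higher rank lattices proved in \cite{DM} is not a consequence of these properties. Since we may start from a dense countable subgroup, we also see that $\Homeo(D)$ has a dense subgroup which is Kazhdan as a discrete group. Here are two further consequences.

\begin{cor}\label{cor:extension}
Let $H$ be a countable group of homeomorphisms of a dendrite $Y$. Then $H$ embeds into a group $G$ as in Theorem \ref{main:dendrite}, in such a way that $Y$ embeds $H$-equivariantly into $D$.
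\end{cor}

\begin{cor}\label{cor:hyperbolic}
Some torsion-free hyperbolic group with Property (T) admits an action on $D$, not necessarily faithful, all of whose orbits are dense.
\end{cor}

Let us outline the proofs and indicate where their ingredients come from. The second condition of Theorem \ref{main:criterion} is the relation defining a \emph{mitosis} in the sense of Baumslag, Dyer and Heller \cite{BDH}. It implies that $\varphi(G)$ almost fixes a point in every action of $G$. This step is a variant of the splitting of reduced cohomology for products \cite{Shalom,BFGM}. An ultraproduct argument, of the kind familiar from the study of reduced cohomology \cite{Shalom}, makes the statement uniform over all actions. The main new point is that an action of $G$ composed with $\varphi$ is again an action of $G$. Together with the third condition, this shows that the largest normalised displacement $m$ of an element of $R$, taken over all actions, satisfies $m \leq m/2+C$ for a constant $C$ independent of the element. We then conclude by bounded generation, whose use in proving Property (T) is due to Shalom \cite{ShalomBG}.

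In order to apply the criterion, we let a homeomorphism of $D$ act on a bouquet of copies of $D$, rooted in all possible ways, and we place this bouquet inside $D$. The relations of Theorem \ref{main:criterion} then come from infinite repetition, as in \cite{Mather}. It remains to find a finitely generated subgroup which is stable under this endomorphism. We store countably many homeomorphisms in a single one, as in \cite{Galvin,CF}, but we arrange that the latter also stores a copy of itself.

Property (T) was recently established for other relatives of $V$, the higher Brin--Thompson groups, by Fournier-Facio, Sauer and Schesler \cite{FSS}. These groups are defined by actions on Cantor sets, and we do not use this result.

Our construction permutes infinitely many branches around one point, so it does not answer the following refinement of the problem.

\begin{question}
Can a countable Kazhdan group act non-elementarily on a dendrite all of whose points have finite order?
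\end{question}

Section \ref{section:preliminaries} collects what we need about Banach spaces and dendrites. Section \ref{section:reducible} studies reducible homeomorphisms of $D$ and constructs the endomorphism. Theorem \ref{main:criterion} is proved in Section \ref{section:rigidity}, which does not depend on Section \ref{section:reducible}. Theorem \ref{main:dendrite} and its corollaries are proved in Section \ref{section:actions}.

\section{Preliminaries}\label{section:preliminaries}

\subsection{Uniformly convex spaces}

\noindent
Our Banach spaces are real, and actions on them are by affine isometries.

\begin{definition}
Given a function $\omega : (0,\infty) \to (0,\infty)$, let $\mathcal{E}(\omega)$ be the class of Banach spaces in which, for every $\epsilon>0$,
$$\|u\| \leq 1, \ \|v\| \leq 1, \ \|u-v\|> \epsilon \quad \Longrightarrow \quad \|(u+v)/2\| \leq 1-\omega(\epsilon).$$
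A Banach space is \emph{uniformly convex} if it belongs to some $\mathcal{E}(\omega)$.
\end{definition}

\noindent
Each class $\mathcal{E}(\omega)$ is closed under ultraproducts. A uniformly convex space $E$ is reflexive, and $\ell^2(S,E)$ is uniformly convex for every finite set $S$ \cite{Day}. A non-empty bounded subset of $E$ has a unique circumcentre, so an action on $E$ with a bounded orbit has a fixed point; see \cite{BFGM}. We also need a classical form of the mean ergodic theorem.

\begin{lemma}\label{lem:projection}
Let $\pi$ be a linear isometric representation of a group $H$ on a uniformly convex space $E$. For every $w \in E$, the closed convex hull $C(w)$ of $\pi(H)w$ contains a unique fixed vector $Pw$. The map $P$ is a linear projection of norm at most one. It satisfies $P\pi(h)=P$ for all $h \in H$, and it commutes with every bounded operator which commutes with $\pi(H)$.
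\end{lemma}

\begin{proof}
The unique vector of minimal norm in $C(w)$ is fixed. Given $\ell \in E^*$, the Ryll-Nardzewski theorem provides an invariant functional $\ell'$ in the closed convex hull of the orbit of $\ell$. It agrees with $\ell$ on fixed vectors and is constant on each $C(w)$. So $\ell(u)=\ell'(w)$ for every fixed vector $u \in C(w)$. This proves that $Pw$ is unique and depends linearly on $w$. Clearly $\|Pw\| \leq \|w\|$, and the other assertions follow from uniqueness.
\end{proof}

\subsection{Wa\.zewski's dendrite}\label{section:dendrite}

\noindent
General references on dendrites are \cite[Chapter X]{Nadler} and \cite{DM}. Two points $p,q$ of a dendrite are joined by a unique arc $[p,q]$, which lies in every connected subset containing $p$ and $q$. The points of $[p,q]$ are said to be \emph{between} $p$ and $q$. The \emph{order} of a point is the number of components of its complement. \emph{Endpoints} have order one, and \emph{branch points} have order at least three. There are at most countably many branch points. Compact real trees are dendrites, and every dendrite is homeomorphic to a compact real tree \cite{MO}.

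\medskip \noindent
We use two known facts, for which we refer to \cite[Theorem 6.2]{CD} and \cite[Proposition 6.1]{DMstructure} respectively.

\begin{thm}\label{thm:Wazewski}
Up to homeomorphism, there is a unique dendrite $D$, not reduced to a point, whose branch points have infinite order and are dense in every arc. The group $\Homeo(D)$ is transitive on ordered pairs of distinct branch points, and on ordered triples of branch points which do not lie on a common arc.
\end{thm}

\paragraph{A model.} Let $\Gamma=\langle t \rangle \ast \Q$ be the free product of an infinite cyclic group with the additive group of rationals. Let $X$ be the quotient of $\Gamma \times \mathbb{R}$ by the identifications
$$(\gamma q,y) \sim (\gamma,q+y) \quad \text{and} \quad (\gamma t,0) \sim (\gamma,0), \qquad \gamma \in \Gamma, \ q \in \Q, \ y \in \mathbb{R}.$$
So $X$ consists of one line for each coset $\gamma\Q$, and these lines are glued at their rational points following the Bass--Serre tree of $\Gamma$. It is a real tree on which $\Gamma$ acts isometrically. Let $o$ be the image of $(1,0)$. The set of branch points of $X$ is $T=\Gamma o$. They have infinite order and are dense in every arc.

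\medskip \noindent
Now enumerate the lines, and change the metric so that the $j$-th line becomes an open interval of length $2^{-j}$. The resulting real tree is totally bounded, so its completion is a dendrite. The new points are endpoints, since $X$ is connected and dense. By Theorem \ref{thm:Wazewski}, the completion is homeomorphic to $D$. From now on we identify it with $D$, and we denote its metric by $d$.

\medskip \noindent
An \emph{isomorphism} between two subsets of $T$ is a bijection which, together with its inverse, preserves betweenness. The next lemma is known \cite{DMW}. It allows us to regard $\Homeo(D)$ as the group of automorphisms of $T$.

\begin{lemma}\label{lem:extension}
Every automorphism $g$ of $T$ extends uniquely to a homeomorphism of $D$.
\end{lemma}

\begin{proof}
It is enough to show that $g$ is uniformly continuous, since the same will hold for $g^{-1}$. Otherwise, by compactness, there are $p_n,q_n \in T$ with $d(p_n,q_n) \to 0$ such that $gp_n$ and $gq_n$ converge to distinct points $p$ and $q$. Choose distinct $u,v \in T$ in $[p,q] \setminus \{p,q\}$. For $n$ large, both lie in $[gp_n,gq_n]$. Hence $d(p_n,q_n) \geq d(g^{-1}u,g^{-1}v)>0$, a contradiction.
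\end{proof}

\noindent
Every $v \in T$ can be written uniquely as $v=\gamma_v o$, where
$$\gamma_v=t^{n_1}q_1 \cdots t^{n_k}q_k, \qquad k \geq 0, \quad q_1, \ldots, q_k \in \Q \setminus \{0\}, \quad n_1 \in \Z, \quad n_2, \ldots, n_k \in \Z \setminus \{0\}.$$
The \emph{height} of $v$ is $\hgt(v)=|n_1|+\cdots+|n_k|$. For $n \in \Z$, the \emph{sector} $T_n$ consists of $o$ and of the points with $k \geq 1$ and $n_1=n$. We have $T_n=t^nT_0$, and
\begin{equation}\label{eq:height}
\hgt(\gamma_v w) \leq \hgt(v)+\hgt(w) \ \ (v,w \in T), \qquad \hgt(t^nw)=|n|+\hgt(w) \ \ (w \in T_0 \setminus \{o\}).
\end{equation}
The inequality holds because reducing a word does not increase the sum of the absolute values of the exponents of $t$.

\medskip \noindent
A \emph{block} is a non-empty union of sectors. If $p$ and $q$ lie in different sectors, then $[p,q]=[p,o] \cup [o,q]$. Therefore, when $T$ is decomposed into blocks pairwise meeting only at $o$, any bijection of $T$ which fixes $o$ and permutes these blocks by isomorphisms is an automorphism. Similarly, every injection $\sigma : \Z \to \Z$ defines an isomorphism $\widehat{\sigma}$ from $T$ onto a block, by
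$$\widehat{\sigma}(t^nw)=t^{\sigma(n)}w, \qquad n \in \Z, \ w \in T_0.$$

\paragraph{Cones.} A \emph{branch} at $v \in T$ is a component of $D \setminus \{v\}$. The complement of such a branch is a \emph{cone} with \emph{root} $v$. A cone is closed, and its root is its only boundary point. There are countably many cones. A cone is determined by its root and any branch point outside it, so $\Homeo(D)$ is transitive on cones by Theorem \ref{thm:Wazewski}. Notice that $T_n \setminus \{o\}$ is the set of branch points in a union of two branches at $o$.

\begin{lemma}\label{lem:cones}
Endpoints are dense in $D$, and each of them has a basis of neighbourhoods made of cones. In particular, a non-empty open set contains arbitrarily many pairwise disjoint cones.
\end{lemma}

\begin{proof}
Through each point of $T$ pass arbitrarily short lines, whose extremities are endpoints. This proves density. Given an endpoint $\xi$, choose $v_n \in T \setminus \{o\}$ tending monotonically to $\xi$ along $[o,\xi]$. The cones $\{p \mid v_n \in [o,p]\}$ form a decreasing sequence of compact neighbourhoods of $\xi$. Their intersection is $\{p \mid \xi \in [o,p]\}=\{\xi\}$, so they form a basis.
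\end{proof}

\section{Reducible homeomorphisms of Wa\.zewski's dendrite}\label{section:reducible}

\noindent
For $K \subset D$, let $\Fix(K)$ be the group of homeomorphisms of $D$ which are the identity on $K$. The following definition is modelled on \cite{Genevois}, with cones in place of dyadic intervals.

\begin{definition}
A homeomorphism of $D$ is \emph{reducible} if it belongs to $\Fix(K)$ for some cone $K$.
\end{definition}

\subsection{Bounded generation}

\noindent
Our first lemma moves a cone while keeping two others fixed.

\begin{lemma}\label{lem:move}
Let $B_1,B_2$ be disjoint cones, and let $K,K'$ be cones disjoint from $B_1 \cup B_2$. Then some $f \in \Fix(B_1 \cup B_2)$ sends $K$ onto $K'$.
\end{lemma}

\begin{proof}
The roots of three pairwise disjoint cones do not lie on an arc. Indeed, the complement of each cone is connected and contains the other two roots. By Theorem \ref{thm:Wazewski}, some homeomorphism $f_0$ fixes the roots of $B_1$ and $B_2$ and sends the root of $K$ to that of $K'$. It preserves $B_1$ and $B_2$, and sends $K$ onto $K'$. Let $f$ be the identity on $B_1 \cup B_2$ and agree with $f_0$ elsewhere.
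\end{proof}

\noindent
Choose one such $f$ for each quadruple $(B_1,B_2,K,K')$. This defines a countable set $\mathcal{F}$ of reducible homeomorphisms.

\medskip \noindent
Let $U$ be one of the two branches at $o$ which meet $T_0$. Set $K_1=D \setminus U$, and choose four disjoint cones $K_2,K_3,B_1,B_2$ in $U$. By Lemma \ref{lem:move}, there are $f_2,f_3 \in \mathcal{F}$ with $f_iK_1=K_i$. We set $f_1=1$, and we keep the notation $K_i,f_i$ for the rest of the article.

\begin{lemma}\label{lem:generate}
The group $\Homeo(D)$ is generated by reducible elements.
\end{lemma}

\begin{proof}
Let $g \in \Homeo(D)$. If $B$ is a small enough cone around an endpoint, then $B \cup gB \neq D$, so there are two disjoint cones outside $B \cup gB$. Hence some $f \in \mathcal{F}$ sends $gB$ onto $B$. Now $fg$ preserves $B$ and fixes its root. It is therefore the product of an element of $\Fix(B)$ and an element of $\Fix(D \setminus B)$, both of which are reducible.
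\end{proof}

\noindent
The next statement corresponds to the decomposition of the elements of $V$ in \cite{Genevois}. It applies to $\Homeo(D)$, but also to subgroups about which we know very little.

\begin{prop}\label{prop:four}
Let $G \leq \Homeo(D)$ be a subgroup which contains $\mathcal{F}$ and is generated by reducible elements. Set $R=G \cap \Fix(K_1)$. Then each element of $G$ is a product of four elements of $R \cup f_2Rf_2^{-1} \cup f_3Rf_3^{-1}$.
\end{prop}

\begin{proof}
We begin by realising germs by reducible elements.

\begin{claim}\label{claim:germ}
Let $g \in G$, let $\xi$ be an endpoint, and let $K$ be a cone containing neither $\xi$ nor $g\xi$. Then some $h \in G \cap \Fix(K)$ agrees with $g$ near $\xi$.
\end{claim}

\noindent
Assume first that $g$ is reducible. By Lemma \ref{lem:cones}, it is the identity on some cone $K'$ which avoids $\xi$ and $g\xi$. By the same lemma, there are two disjoint cones, disjoint from $K \cup K'$, whose union is a neighbourhood of $\{\xi,g\xi\}$. So some $f \in \mathcal{F}$ is the identity near $\xi$ and $g\xi$ and sends $K$ onto $K'$. We take $h=f^{-1}gf$.

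\medskip \noindent
In general, we argue by induction on the number of reducible elements of $G$ needed to write $g$. Write $g=sg'$, where $s \in G$ is reducible and the claim holds for $g'$. Choose a cone $K''$ avoiding $\xi$, $g'\xi$ and $g\xi$. There are $h',h'' \in G \cap \Fix(K'')$ such that $h'$ agrees with $g'$ near $\xi$, and $h''$ agrees with $s$ near $g'\xi$. Then $h''h'$ is reducible and agrees with $g$ near $\xi$. Applying the first case to $h''h'$ proves the claim.

\medskip \noindent
Now let $g \in G$. Fix an endpoint $\xi \in K_1$, and choose $i \in \{2,3\}$ such that $g\xi \notin K_i$. By Claim \ref{claim:germ}, there is $h \in G \cap \Fix(K_i)$ such that $h^{-1}g$ is the identity on a cone $K \subset K_1$. Let $f \in \mathcal{F} \cap \Fix(K_2 \cup K_3)$ send $K_1$ onto $K$. Then $f^{-1}h^{-1}gf \in R$, and
$$g=h \cdot f \cdot (f^{-1}h^{-1}gf) \cdot f^{-1}.$$
Since $G \cap \Fix(K_j)=f_jRf_j^{-1}$ for every $j$, this is the required decomposition.
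\end{proof}

\subsection{Reducible copies of homeomorphisms}

\noindent
We now associate reducible homeomorphisms to an arbitrary one. As a homeomorphism of $D$ need not fix $o$, we use copies of $D$ rooted at all the branch points simultaneously.

\medskip \noindent
Let $\Sigma=\Z \sqcup \{\ast\}$ and $\N=\{0,1,\ldots\}$. Choose an injection
$$\beta : \Sigma \times \N \times T \times \Z \to \{1,2,\ldots\} \quad \text{such that} \quad \beta(k,i,v,n)>\hgt(v)+|n|.$$
This is possible because the domain is countable. For $(k,i,v) \in \Sigma \times \N \times T$, set
$$e_{k,i,v}=\widehat{\sigma} \circ \gamma_v^{-1}, \quad \text{where} \ \sigma=\beta(k,i,v,\cdot).$$
The map $e_{k,i,v}$ is an isomorphism from $T$ onto a block, and it sends $v$ to $o$. Blocks associated to distinct triples meet only at $o$. Moreover,
\begin{equation}\label{eq:increase}
\hgt(e_{k,i,v}(p))>\max(\hgt(v),\hgt(p)) \quad \text{for all} \ p \in T \setminus \{v\}.
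\end{equation}
Indeed, write $p=\gamma_vt^nw$ with $w \in T_0 \setminus \{o\}$. By (\ref{eq:height}),
$$\hgt(e_{k,i,v}(p))=\beta(k,i,v,n)+\hgt(w)>\hgt(v)+|n|+\hgt(w) \geq \hgt(p).$$

\noindent
Given a family $\mathbf{g}=(g_k)_{k \in \Sigma}$ of homeomorphisms of $D$, define $\Phi(\mathbf{g})$ by
$$\Phi(\mathbf{g}) : e_{k,i,v}(p) \mapsto e_{k,i,g_kv}(g_kp),$$
and by the identity on the sectors $T_m$ such that $m$ is not a value of $\beta$. This map fixes $o$ and permutes our blocks by isomorphisms, so it is an automorphism of $T$. We obtain a homomorphism
$$\Phi : \Homeo(D)^\Sigma \to \Fix(T_{-1}).$$
Let $\varphi_k$ be its restriction to the factor indexed by $k$. The images of $\varphi_k$ and $\varphi_l$ commute when $k \neq l$. The elements of $\Fix(T_{-1})$ are the identity on two branches at $o$, so they are reducible.

\begin{lemma}\label{lem:constants}
There exist $\rho,a,b,c \in \Fix(T_{-1})$ with the following properties.
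\begin{itemize}
	\item[(i)] For every family $\mathbf{g}$, one has $\rho^{-1}\Phi(\mathbf{g})\rho=\Phi(\mathbf{g}')$, where $g'_k=g_{k+1}$ for $k \in \Z$ and $g'_\ast=g_\ast$.
	\item[(ii)] For every $g \in \Homeo(D)$, one has $a\varphi_0(g)a^{-1}=\varphi_\ast(g)$.
	\item[(iii)] For every family $\mathbf{g}$ with $g_\ast=1$, one has $b\Phi(\mathbf{g})b^{-1}=\varphi_\ast(g_0)\Phi(\mathbf{g})$.
	\item[(iv)] For every $r \in \Fix(K_1)$, one has $c\varphi_0(r)c^{-1}=r\varphi_0(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Any bijection between two subsets of $\N$ extends to a permutation $\sigma$ of $\Z$ which fixes $-1$, and then $\widehat{\sigma} \in \Fix(T_{-1})$. We define each of our four elements by such a bijection. Observe that, if $\sigma$ sends $\beta(k,i,v,n)$ to $\beta(k',i',v,n)$ for all $v$ and $n$, then $\widehat{\sigma} \circ e_{k,i,v}=e_{k',i',v}$ for all $v$.

\medskip \noindent
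For $\rho$, send $\beta(k,i,v,n)$ to $\beta(k+1,i,v,n)$, with the convention $\ast+1=\ast$. For $a$, send $\beta(0,i,v,n)$ to $\beta(\ast,i,v,n)$. The observation gives (i) and (ii).

\medskip \noindent
For $b$, fix $\beta(k,i,v,n)$ when $k \in \Z \setminus \{0\}$, and send
$$\beta(0,2i,v,n) \mapsto \beta(0,i,v,n), \qquad \beta(0,2i+1,v,n) \mapsto \beta(\ast,i,v,n).$$
If $g_\ast=1$, then $\Phi(\mathbf{g})$ is the identity outside the sectors indexed by the domain of this bijection. Its conjugate by $b$ acts through $g_k$ on the blocks with first index $k \in \Z$, through $g_0$ on those with first index $\ast$, and trivially elsewhere. This is (iii).

\medskip \noindent
For $c$, set $m_i=\beta(0,i,o,0)$. Send $m_0$ to $0$ and $m_{i+1}$ to $m_i$, and fix $\beta(0,i,v,n)$ whenever $(v,n) \neq (o,0)$. An element $r \in \Fix(K_1)$ fixes $o$, preserves $T_0$, and is the identity on the other sectors. So $\varphi_0(r)$ acts on each $T_{m_i}$ as $t^{m_i}rt^{-m_i}$. It preserves the union of the remaining sectors $T_{\beta(0,i,v,n)}$, on which $c$ is the identity, and it is trivial elsewhere. Consequently, $c\varphi_0(r)c^{-1}$ agrees with $r$ on $T_0$ and with $\varphi_0(r)$ on every other sector. This is (iv).
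\end{proof}

\noindent
Our last lemma produces a homeomorphism which contains copies of countably many given homeomorphisms, together with a copy of itself.

\begin{lemma}\label{lem:self}
For every sequence $g_1,g_2,\ldots$ in $\Homeo(D)$, there exists $z \in \Homeo(D)$ such that $z=\Phi(\mathbf{g})$, where the family $\mathbf{g}$ is completed by $g_0=z$ and by $g_k=1$ for $k<0$ and $k=\ast$.
\end{lemma}

\begin{proof}
For $y \in \Homeo(D)$, let $\Theta(y)$ be the image under $\Phi$ of the family completed in the same way, but with $g_0=y$. Write $y \equiv_m y'$ if $y$ and $y'$ agree on all the points of $T$ of height less than $m$, and so do their inverses. We claim that
$$y \equiv_m y' \quad \Longrightarrow \quad \Theta(y) \equiv_{m+1} \Theta(y').$$
The only points whose images under $\Theta(y)^{\pm 1}$ depend on $y$ are the points $e_{0,i,v}(p)$ with $p \neq v$. These images are determined by $y^{\pm 1}v$ and $y^{\pm 1}p$. So the claim follows from (\ref{eq:increase}).

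\medskip \noindent
Set $z_0=1$ and $z_{m+1}=\Theta(z_m)$. By induction, $z_m \equiv_m z_{m+1}$ for all $m$. Hence $(z_m)$ and $(z_m^{-1})$ are eventually constant at each point of $T$. Their limits are inverse to each other and preserve betweenness. They define $z \in \Homeo(D)$ with $z \equiv_m z_m$ for all $m$. Finally, $\Theta(z) \equiv_{m+1} z_{m+1} \equiv_{m+1} z$ for all $m$, so $\Theta(z)=z$.
\end{proof}

\section{Banach rigidity}\label{section:rigidity}

\noindent
In this section, we prove Theorem \ref{main:criterion}. Let $G,\varphi,R,a,b,c$ be as in its statement. Since $R$ consists of commutators, the first condition implies that $G$ has finite abelianisation.

\medskip \noindent
Fix a finite symmetric generating set $S$ of $G$, with word length $|\cdot|$. For an action $\alpha$ of $G$ on a Banach space $E$ and a point $x \in E$, set
$$\delta_\alpha(x)=\Big( \sum_{s \in S} \|\alpha(s)x-x\|^2 \Big)^{1/2} \quad \text{and} \quad \delta(\alpha)=\inf_{x \in E} \delta_\alpha(x).$$
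We have $\|\alpha(g)x-x\| \leq |g| \, \delta_\alpha(x)$ for all $g \in G$. Conjugating $\alpha$ by an isometry of $E$ does not change $\delta(\alpha)$.

\begin{lemma}\label{lem:almost}
For every action $\alpha$ of $G$ on a uniformly convex space $E$, one has $\delta(\alpha \circ \varphi)=0$.
\end{lemma}

\begin{proof}
Consider the commuting actions $\alpha_1(g)=\alpha(\varphi(g))$ and $\alpha_2(g)=\alpha(a\varphi(g)a^{-1})$. Their product is $\alpha_3(g)=\alpha(b\varphi(g)b^{-1})$. The three actions are conjugate, so $\delta(\alpha_1)$, $\delta(\alpha_2)$ and $\delta(\alpha_3)$ have a common value $\lambda$.

\medskip \noindent
For $i=1,2$, let $\pi_i$ be the linear part of $\alpha_i$, and let $P_i$ be the projection given by Lemma \ref{lem:projection}. The operator $P_1$ commutes with $\pi_2(G)$, hence with $P_2$. We let $\pi_i$ and $P_i$ act coordinatewise on $\ell^2(S,E)$. By uniqueness, $P_i$ is also the projection which Lemma \ref{lem:projection} associates to $\pi_i$ on this space. Fix $x \in E$, and set
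$$w_i=(\alpha_i(s)x-x)_{s \in S} \in \ell^2(S,E), \qquad i=1,2,3.$$

\begin{claim}\label{claim:projections}
We have $P_1P_2w_3=0$, $\|P_1w_3\| \geq \lambda$ and $\|P_2w_3\| \geq \lambda$.
\end{claim}

\noindent
Because $P_i\pi_i(g)=P_i$, the map $g \mapsto P_i(\alpha_i(g)x-x)$ is a homomorphism from $G$ to $E$. It vanishes since $G$ has finite abelianisation. Thus $P_1w_1=P_2w_2=0$. From
$$\alpha_3(s)x-x=\pi_2(s)(\alpha_1(s)x-x)+(\alpha_2(s)x-x)$$
we get $P_2w_3=P_2w_1$, and then $P_1P_2w_3=P_2P_1w_1=0$.

\medskip \noindent
Next, let $y=\sum_h \mu_h \, \alpha_2(h)x$ be a finite convex combination. As $\alpha_1$ and $\alpha_2$ commute,
$$(\alpha_1(s)y-y)_{s \in S}=\sum_h \mu_h \, \pi_2(h)w_1.$$
The left-hand side has norm at least $\lambda$. So every vector in the closed convex hull of $\pi_2(G)w_1$ has norm at least $\lambda$, and this applies to $P_2w_1=P_2w_3$. Exchanging the two indices completes the proof of the claim.

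\medskip \noindent
Suppose that $\lambda>0$, and let $x$ vary so that $\|w_3\| \to \lambda$. We have
$$\lambda \leq \|P_2w_3\| \leq \left\| \frac{w_3+P_2w_3}{2} \right\| \leq \|w_3\|,$$
where the second inequality is obtained by applying $P_2$ to the midpoint. By uniform convexity, $\|w_3-P_2w_3\| \to 0$. On the other hand, Claim \ref{claim:projections} gives
$$\lambda \leq \|P_1w_3\|=\|P_1(w_3-P_2w_3)\| \leq \|w_3-P_2w_3\|,$$
a contradiction.
\end{proof}

\noindent
We now fix a function $\omega$, and we only consider actions on spaces of the class $\mathcal{E}(\omega)$. The next lemma is a uniform version of the previous one.

\begin{lemma}\label{lem:uniform}
There exists $L \geq 0$ with the following property. For every action $\alpha$ of $G$ on a space $E \in \mathcal{E}(\omega)$ and every $x \in E$, some $y \in E$ satisfies
$$\|y-x\| \leq L \, \delta_\alpha(x) \quad \text{and} \quad \delta_{\alpha \circ \varphi}(y) \leq \frac{1}{4} \, \delta_\alpha(x).$$
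\end{lemma}

\begin{proof}
Otherwise, for each $n \geq 1$, there is a counterexample $(E_n,\alpha_n,x_n)$ with $L=n$. We have $\delta_{\alpha_n}(x_n)>0$, since otherwise $y=x_n$ would do. After conjugating by a translation and a homothety, we may assume that $x_n=0$ and $\delta_{\alpha_n}(0)=1$. Then $\|\alpha_n(g)0\| \leq |g|$ for all $g$ and $n$. So the $\alpha_n$ define an action $\alpha$ of $G$ on the ultraproduct $E \in \mathcal{E}(\omega)$ of the $E_n$ along a non-principal ultrafilter.

\medskip \noindent
By Lemma \ref{lem:almost}, some $y \in E$ satisfies $\delta_{\alpha \circ \varphi}(y)<1/4$. Represent $y$ by a bounded sequence $(y_n)$. For almost every $n$ with respect to the ultrafilter, we have $\|y_n\| \leq n$ and $\delta_{\alpha_n \circ \varphi}(y_n)<1/4$. This contradicts the choice of $\alpha_n$.
\end{proof}

\noindent
We can now bound the displacements of all the elements of $R$, independently of their word lengths.

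\begin{lemma}\label{lem:bounded}
For every action $\alpha$ of $G$ on a space $E \in \mathcal{E}(\omega)$, every $x \in E$ and every $r \in R$,
$$\|\alpha(r)x-x\| \leq (4|c|+8L) \, \delta_\alpha(x).$$
\end{lemma}

\begin{proof}
Fix $r \in R$. Let $m \geq 0$ be the least constant such that
$$\|\alpha(r)x-x\| \leq m \, \delta_\alpha(x)$$
for all actions $\alpha$ of $G$ on spaces of $\mathcal{E}(\omega)$ and all points $x$. It is finite, since $m \leq |r|$.

\medskip \noindent
Given $\alpha$ and $x$, let $y$ be the point provided by Lemma \ref{lem:uniform}. The definition of $m$ applies to the action $\alpha \circ \varphi$, so
$$\|\alpha(\varphi(r))y-y\| \leq m \, \delta_{\alpha \circ \varphi}(y) \leq \frac{m}{4} \, \delta_\alpha(x).$$
Hence $\|\alpha(\varphi(r))x-x\| \leq (2L+m/4) \, \delta_\alpha(x)$. Since $r=c\varphi(r)c^{-1}\varphi(r)^{-1}$, the triangle inequality yields
$$\|\alpha(r)x-x\| \leq \left( 2|c|+4L+\frac{m}{2} \right) \delta_\alpha(x).$$
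This holds for all $\alpha$ and $x$. Therefore $m \leq 2|c|+4L+m/2$, which is the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:criterion}]
Let $G$ act on a uniformly convex space $E$. Choose $\omega$ with $E \in \mathcal{E}(\omega)$, and fix $x \in E$. By Lemma \ref{lem:bounded} and the finiteness of $F$, the elements of $R \cup F$ move $x$ by at most some constant $M$. So every element of $G$ moves $x$ by at most $NM$, and the circumcentre of the orbit of $x$ is a fixed point. Property (T) follows from the case of Hilbert spaces, by the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}.
\end{proof}

\section{Actions on dendrites}\label{section:actions}

\noindent
We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{main:dendrite}]
Let $C \leq \Homeo(D)$ be a countable subgroup. After enlarging it, we may assume that $C$ contains $\mathcal{F}$ and is transitive on the countable set of cones. By Lemma \ref{lem:generate}, Proposition \ref{prop:four} applies to $\Homeo(D)$. So there is a countable set $A \subset \Fix(K_1)$ such that $C \leq \langle A,f_2,f_3 \rangle$.

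\medskip \noindent
Let $\rho,a,b,c$ be given by Lemma \ref{lem:constants}. Enumerate $A \cup \{\rho,a,b,c,f_2,f_3\}$ as $g_1,g_2,\ldots$, and let $z=g_0$ be the homeomorphism which Lemma \ref{lem:self} associates to this sequence. Set
$$G=\langle \rho,a,b,c,f_2,f_3,z \rangle, \qquad \varphi=\varphi_0, \qquad R=G \cap \Fix(K_1).$$

\begin{claim}\label{claim:stable}
We have $\varphi(G) \leq G$ and $C \leq G$.
\end{claim}

\noindent
Let $k \geq 0$. By Lemma \ref{lem:constants}(i), $\rho^{-k}z\rho^k$ is the image under $\Phi$ of a family whose entries of indices $0$ and $\ast$ are $g_k$ and $1$. By (iii) and (ii),
$$\varphi(g_k)=a^{-1} \, [b,\rho^{-k}z\rho^k] \, a \in G.$$
Each of the seven generators of $G$ is one of the $g_k$ with $k \geq 0$, so $\varphi(G) \leq G$. Moreover, for $r \in A$, we have just seen that $\varphi(r) \in G$, and (iv) gives $r=[c,\varphi(r)] \in G$. Hence $C \leq G$, and the claim is proved.

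\medskip \noindent
Let us check the conditions of Theorem \ref{main:criterion}. The seven generators of $G$ are reducible, and $G$ contains $\mathcal{F}$. So Proposition \ref{prop:four} gives the first condition, with $F=\{f_2^{\pm 1},f_3^{\pm 1}\}$ and $N=12$. The second condition follows from Lemma \ref{lem:constants}(ii) and (iii), because the images of $\varphi_0$ and $\varphi_\ast$ commute. The third one is Lemma \ref{lem:constants}(iv). Thus $G$ has the required fixed-point property.

\medskip \noindent
Every point of $D$ lies in a cone, every non-empty open set contains a cone, and $G$ is transitive on cones. It follows that all the orbits are dense.

\medskip \noindent
Finally, we prove simplicity by Higman's double commutator argument \cite{Higman}. Let $H$ be a normal subgroup of $G$ containing an element $u \neq 1$. Since $u$ moves some endpoint, there is a cone $B$ with $uB \cap B=\emptyset$. If $g,h \in G$ are the identity outside $B$, then $ug^{-1}u^{-1}$ commutes with both of them, so
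$$[g,h]=[[g,u],h] \in H.$$
By transitivity on cones, $H$ contains the commutator of any two elements of $G$ which are the identity on a common branch. For $r \in R$, this applies to $c$ and $\varphi(r)$, which both lie in $\Fix(T_{-1})$. So $R \subset H$. The conjugates of $R$ generate $G$ by Proposition \ref{prop:four}, hence $H=G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extension}]
We may assume that $Y$ is a compact real tree not reduced to a point. Choose a countable $H$-invariant subset $Z \subset Y$ which contains the branch points and is dense in every arc. To obtain the last property, it is enough to include a countable dense subset of each arc joining two points of a countable dense subset of $Y$. At each point of $Z$, attach a copy of $D$ by its point $o$, and rescale these copies so that their diameters tend to zero. The result is a compact real tree, which is homeomorphic to $D$ by Theorem \ref{thm:Wazewski}.

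\medskip \noindent
Its set of branch points is naturally $Z \times T$. The action of $H$ on the first factor preserves betweenness, so it extends to an action by homeomorphisms by Lemma \ref{lem:extension}. Since $Z$ is dense in $Y$, this action extends the given one. We conclude by Theorem \ref{main:dendrite}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyperbolic}]
Let $G$ be given by Theorem \ref{main:dendrite}. Like every discrete Kazhdan group, it is a quotient of a finitely presented Kazhdan group $Q$ \cite[Theorem 6.7]{Shalom}. By \cite{OW}, every finitely presented group is the quotient of a torsion-free hyperbolic group by a normal subgroup with Property (T). Let $\Lambda \to Q$ be such an extension. Then $\Lambda$ has Property (T), which is stable under extensions, and it acts on $D$ through $G$.
\end{proof}

\begin{remark}
The groups of Theorem \ref{main:dendrite} act by bi-Lipschitz homeomorphisms for a suitable tree metric on $D$. This follows from the averaging argument of \cite{DKN}. Let $\mu$ be the length measure on $X \subset D$, which is finite and has no atoms. Given a finite symmetric generating set $S$ of $G$ and $0<\theta<1/|S|$, set
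$$\nu=\sum_{g \in G} \theta^{|g|} g_*\mu \quad \text{and} \quad d'(p,q)=\nu([p,q]).$$
The measure $\nu$ is finite and has no atoms, so sets of small diameter have small measure. Since also $d' \geq d$, the tree metric $d'$ defines the topology of $D$. Every $s \in S$ satisfies $s_*\nu \leq \theta^{-1}\nu$, so the generators are $\theta^{-1}$-bi-Lipschitz for $d'$.
\end{remark}

\end{document}
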